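\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{\left|\!\left|\!\left|#1\right|\!\right|\!\right|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Slow propagation at arbitrary coupling]{Slow propagation in disordered quantum spin chains at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
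We prove sub-ballistic propagation and subdiffusive transport in interacting disordered spin chains, with no smallness condition and no localization assumption. In the random quantum Ising chain whose transverse fields have positive density at zero, the following holds at every coupling strength. A signal needs a time at least of order $n^2$ to travel a distance $n$. R\'enyi entropies of index larger than one grow at most as $t^{1/3}$. At infinite temperature, energy profiles on scale $\ell$ are frozen up to time $\ell^z$ for every $z<5/2$, which excludes normal diffusion. The last statement also holds for the magnetization of the Heisenberg chain with random bonds and Gaussian fields, and with constant bonds and Cauchy fields of arbitrarily small width. The proofs turn Fermi's golden rule into a bound valid to all orders: a link of strength $\kappa$ holds for a time $\kappa^{-2}$, where Lieb-Robinson bounds give $\kappa^{-1}$. The exponent for signals is optimal among time-dependent protocols that do not know the random fields.
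\end{abstract}

\maketitle

\section{Introduction}

An arbitrarily weak random potential localizes a single quantum particle on a line. How much of this slowness survives interactions at positive energy density has been debated since the work of Basko, Aleiner, and Altshuler \cite{baa}; see \cite{huveneers} for a recent account. The strongest possibility is many-body localization (MBL). A weaker one is that signals spread more slowly than ballistically, and conserved densities more slowly than diffusively.

The rigorous results that go through localization need a solvable structure, an energy restriction, or a small parameter. The random $XY$ chain is dynamically localized \cite{hss}, and the random $XXZ$ chain has a logarithmic light cone in fixed energy intervals at the bottom of the spectrum \cite{ek}. Imbrie's analysis of the quantum Ising chain \cite{imbrie} requires a weak transverse field and an unproved hypothesis on level spacings. Nachtergaele and Reschke \cite{nr} introduced transmission times and proved that they grow super-linearly when a localized chain is perturbed by sufficiently sparse interactions. De Roeck, Huveneers, and Olla \cite{dho} proved subdiffusion in a similar setting. For dense interactions, De Roeck, Giacomin, Huveneers, and Pro\'sniak \cite{dghp} established the absence of normal heat conduction at very strong disorder; see also \cite{ss}.

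The physics literature expects slow dynamics in thermalizing chains too, because rare weak links act as bottlenecks \cite{agarwal,nrh}. Suppose that links of strength at most $\kappa$ have density $\kappa^\alpha$. The basic case is $\alpha=1$, which occurs when a coupling has positive probability density at zero. By Fermi's golden rule such a link should be crossed at rate $\kappa^2$. For $\alpha<2$, the phenomenological theory of \cite{nrh} then gives
\begin{equation}\label{eq:prediction}
\text{transmission time}\sim n^{2/\alpha},\qquad
\text{entanglement}\sim t^{\alpha/(\alpha+2)},\qquad
\text{relaxation time}\sim \ell^{\,1+2/\alpha}.
\end{equation}

The known rigorous bounds see only the rate $\kappa$. Baldwin, Ehrenberg, Guo, and Gorshkov \cite{begg} proved a Lieb-Robinson bound with dynamical exponent $\max\{1,1/\alpha\}$, showed that it is optimal for general time-dependent Hamiltonians, and asked for rigorous counterparts of the other predictions of \cite{nrh}. Baldwin \cite{baldwin} obtained the exponent $1/\alpha$ for heavy-tailed random fields. At $\alpha=1$ these bounds give no power-law slowdown. There are two obstacles to using the golden rule. It is only the lowest term of an expansion, and it involves spectral measures of the strongly interacting chain on either side of the link, about which little is known.

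We show that averaging over static random fields removes both obstacles. For the quantum Ising chain we prove the first two laws in \eqref{eq:prediction} as one-sided bounds with the predicted exponents, the second for R\'enyi entropies of index larger than one. For the Ising and $XXZ$ chains we prove that relaxation on scale $\ell$ takes a time at least $\ell^{1/2+2/\alpha-o(1)}$. This excludes normal diffusion whenever $\alpha<4/3$. To our knowledge it is the first proof of subdiffusion for these models at $\alpha=1$ that holds for every strength of the interaction and of the disorder.

The proofs rest on three estimates. Proposition \ref{prop:sumrule} is an operator-valued form of the nonlinear Plancherel inequality for $2\times2$ scattering problems \cite{tt}; related estimates for evolutions with more levels are due to Denisov \cite{denisov}. Proposition \ref{prop:golden} shows that, at infinite temperature, the lowest-order formula for the Loschmidt echo \cite{gpsz} bounds all orders up to logarithms. Its proof uses the dyadic summation behind Young's integral \cite{young}. Lemma \ref{lem:wegner} is a Wegner-type estimate for interacting chains. It averages over the mean of the potential in a region, a device familiar from multi-particle localization \cite{chulaevsky}.

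These results fall short of MBL, which is not expected in most of the parameter range we cover. They require weak links or heavy-tailed fields. For constant couplings in bounded fields we add nothing to \cite{dghp}. Our transport exponent is smaller by $1/2$ than the prediction. Signals are measured in the Frobenius norm or in a given initial state, and not in the operator norm used in \cite{nr}.

Section \ref{sec:results} contains the definitions and main results, which are proved in Section \ref{sec:proofs}. Section \ref{sec:applications} specializes them to standard choices of the disorder. The appendix contains two auxiliary estimates.

\section{Slow propagation properties and main results}\label{sec:results}

We consider spin-$1/2$ chains. For $X\subset\Z$, let $\A_X$ be the $C^*$-algebra generated by the Pauli matrices $\sigma^1_x,\sigma^2_x,\sigma^3_x$, $x\in X$, and let $\A_X^1$ be its closed unit ball. Put $\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$ and $S^3=\sigma^3/2$. The normalized trace $\tr$ is the state at infinite temperature, and $\|A\|_2=(\tr A^*A)^{1/2}$ is the Frobenius norm. It satisfies $\|ABC\|_2\le\|A\|\|B\|_2\|C\|$.

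The first model is the \emph{quantum Ising chain} of \cite{imbrie} and \cite[Section 4.2]{nr},
\begin{equation}\label{eq:ising}
H=\sum_x\big(J_x\sigma^3_x\sigma^3_{x+1}+\gamma\Gamma_x\sigma^1_x+h_x\sigma^3_x\big).
\end{equation}
Here $(J_x)$, $(\Gamma_x)$, $(h_x)$ are independent sequences of bounded i.i.d.\ random variables, and $h_x$ has a density bounded by $\rho$. The coupling $\gamma>0$ is arbitrary.

The second model is the \emph{$XXZ$ chain}
\begin{equation}\label{eq:xxz}
H=\sum_x\big(J_x(\sigma^+_{x-1}\sigma^-_x+\sigma^-_{x-1}\sigma^+_x)+\Delta_xS^3_{x-1}S^3_x+h_xS^3_x\big).
\end{equation}
The pairs $(J_x,\Delta_x)$ are bounded and i.i.d., and may be constant. The $h_x$ are i.i.d.\ and independent of these pairs. They have an absolutely continuous density $p$ with finite Fisher information $\mathcal I=\int_{p>0}(p')^2/p$.

For a finite interval $\Lambda$, let $H_\Lambda$ be the sum of the terms supported in $\Lambda$, and $\tau^\Lambda_t(A)=e^{itH_\Lambda}Ae^{-itH_\Lambda}$. The thermodynamic limit $\tau_t$ exists for every realization (see the appendix). Constants $C$ may depend on $\gamma$ and on the distributions, but never on the volume.

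\begin{definition}\label{def:weak}
Let $0<\kappa\le1$. A site $y$ of the Ising chain is $\kappa$-weak if $|\Gamma_y|\le\kappa$. For the $XXZ$ chain we fix one of two conventions: $y$ is $\kappa$-weak if $|J_y|\le\kappa$ (weak bonds), or if $|h_y|\ge1/\kappa$ (strong fields). The chain has weak links with exponent $\alpha>0$ if, for some $c>0$,
\[
\Prob(y\text{ is $\kappa$-weak})\ge c\kappa^\alpha\qquad\text{for all }\kappa\in(0,1].
\]
\end{definition}

\subsection{Transmission Times}

We use the transmission time of \cite{nr} with the Frobenius norm of the commutator. This is the norm measured by out-of-time-order correlators at infinite temperature.

\begin{definition}
For $n\ge2$ and $\epsilon>0$, let
\[
t_n(\epsilon)=\inf\Big\{|t|:\ \sup_{A\in\A^1_{(-\infty,0]},\ B\in\A^1_{[n,\infty)}}\|[\tau_t(A),B]\|_2>\epsilon\Big\}.
\]
\end{definition}

\begin{theorem}\label{thm:transmission}
Suppose the Ising chain has weak links with exponent $\alpha$. Then for all $n\ge2$ and $T,\epsilon>0$,
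\begin{equation}\label{eq:transmission}
\Prob\big(t_n(\epsilon)<T\big)\le\frac{CT}{\epsilon^2n^{2/\alpha}}.
\end{equation}
If $z,s\ge0$ and $z+2s<2/\alpha$, then $n^z/t_n(n^{-s})\to0$ almost surely.
\end{theorem}

The same time scale governs signals in any given initial state. It even persists under external driving, as long as the driving is chosen without knowledge of the fields $h_x$.

\begin{definition}
A protocol on $[0,n]$ is a Hamiltonian
\[
H(t)=\sum_{x=0}^{n-1}J_x(t)\sigma^3_x\sigma^3_{x+1}+\sum_{x=0}^n\big(g_x(t)\sigma^1_x+(h_x+u_x(t))\sigma^3_x\big),\qquad|g_x(t)|\le\gamma|\Gamma_x|,
\]
together with a unit vector $\psi$ and a unitary $A\in\A_0$. The controls $J_x(t),g_x(t),u_x(t)$ are real and piecewise continuous. The controls, $\psi$, and $A$ may depend on $(J_x)$ and $(\Gamma_x)$, but not on $(h_x)$. If $U(t)$ is the propagator, the signal at time $t$ is
\[
\mathcal S(t)=\sup_{B\in\A_n^1}\big|\langle U(t)A\psi,BU(t)A\psi\rangle-\langle U(t)\psi,BU(t)\psi\rangle\big|\in[0,2].
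\]
\end{definition}

The static Hamiltonian \eqref{eq:ising} is a special case.

\begin{theorem}\label{thm:protocol}
Suppose the Ising chain has weak links with exponent $\alpha$.
\begin{enumerate}
\item[(i)] Every protocol on $[0,n]$, $n\ge2$, satisfies $\E\,\mathcal S(t)\le C\,t^{1/2}n^{-1/\alpha}$ for all $t\ge0$.
\item[(ii)] Suppose also that $\Prob(|\Gamma_0|\le\kappa)\le C\kappa^\alpha$ for all $\kappa>0$, and let $z>\max\{1,2/\alpha\}$. Then there are protocols with uniformly bounded controls such that $\mathcal S(n^z)\to2$ in probability as $n\to\infty$.
\end{enumerate}
\end{theorem}

For $\alpha\le2$, the exponent $2/\alpha$ is therefore the exact speed limit in this class.

\subsection{Entanglement}

Let $\Lambda=[-L,L]$, and let $\psi$ be a deterministic joint unit eigenvector of the $\sigma^3_x$, for example the N\'eel state. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of the reduced density matrix of $e^{-itH_\Lambda}\psi$ on $[-L,0]$. The R\'enyi entropy of index $\nu>1$ is $R_\nu(t)=(1-\nu)^{-1}\log\sum_j\lambda_j^\nu$.

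\begin{theorem}\label{thm:entanglement}
Suppose the Ising chain has weak links with exponent $\alpha$. Then for all $L$, $\psi$, $\nu>1$, and $t\ge0$,
\[
\E R_\nu(t)\le C\frac{\nu}{\nu-1}(1+t)^{\alpha/(\alpha+2)}.
\]
\end{theorem}

\subsection{Transport}

Let $q_x$ be the density of the conserved quantity. For the Ising chain it is the energy, that is, the $x$-th summand of \eqref{eq:ising}. For the $XXZ$ chain it is $q_x=S^3_x$. For a real function $f\in C_c(\R)$, the fluctuation of this density on scale $\ell$ is
\[
Q_\ell(f)=\ell^{-1/2}\sum_xf(x/\ell)\,q_x.
\]
The $q_x$ are traceless and mutually orthogonal, so $\E\|Q_\ell(f)\|_2^2\to\E\|q_0\|_2^2\int f^2$. Normal diffusion with constant $D>0$ means that
\begin{equation}\label{eq:diffusion}
\lim_{\ell\to\infty}\E\tr\big(\tau_{s\ell^2}(Q_\ell(f))\,Q_\ell(f)\big)=\E\|q_0\|_2^2\,\big\langle f,e^{sD\partial^2}f\big\rangle,\qquad s>0.
\end{equation}

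\begin{theorem}\label{thm:transport}
Suppose the Ising chain or the $XXZ$ chain has weak links with exponent $\alpha$. Then for every $f\in C_c(\R)$ and every $z<\frac12+\frac2\alpha$,
\[
\lim_{\ell\to\infty}\ \sup_{|t|\le\ell^z}\E\big\|\tau_t(Q_\ell(f))-Q_\ell(f)\big\|_2^2=0.
\]
In particular, if $\alpha<4/3$, then \eqref{eq:diffusion} holds with $D=0$, and the chain is not normally diffusive.
\end{theorem}

\section{Proofs of Main Results}\label{sec:proofs}

\subsection{Proofs of results about transmission times and entanglement}

We begin with an estimate for one spin in an arbitrary environment.

\begin{proposition}\label{prop:sumrule}
On a finite chain containing $y$, let $G(t)$ be a piecewise continuous Hamiltonian that commutes with $\sigma^3_y$. Let $g(t)$ be real and piecewise continuous, with $|g(t)|\le g$. For $h\in\R$, let $U_h(t)$ and $U^0_h(t)$ be the propagators of
\[
G(t)+h\sigma^3_y+g(t)\sigma^1_y\qquad\text{and}\qquad G(t)+h\sigma^3_y.
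\]
If $\psi$ is a unit eigenvector of $\sigma^3_y$, then for all $t\ge0$,
\begin{align}
\int_\R\big\|U_h(t)\psi-U^0_h(t)\psi\big\|^2\,dh&\le\pi g^2t,\label{eq:sum1}\\
-\int_\R\log\big|\langle U^0_h(t)\psi,U_h(t)\psi\rangle\big|^2\,dh&\le\pi g^2t.\label{eq:sum2}
\end{align}
For an arbitrary unit vector $\psi$, \eqref{eq:sum1} holds with $2\pi$ in place of $\pi$.
\end{proposition}

\begin{proof}
Let $\sigma^3_y\psi=s\psi$ and $P=(1-s\sigma^3_y)/2$. Then $P\psi=0$ and $h\sigma^3_y=sh+\mu P$, with $\mu=-2sh$. For complex $\mu$, let $\varphi_\mu$ solve
\[
i\dot\varphi_\mu=\big(G(t)+g(t)\sigma^1_y+\mu P\big)\varphi_\mu,\qquad\varphi_\mu(0)=\psi.
\]
Put $\psi(t)=U^0_0(t)\psi$ and $F(\mu)=\langle\psi(t),\varphi_\mu(t)\rangle$. The phases $e^{-isht}$ cancel, so
\[
\langle U^0_h(t)\psi,U_h(t)\psi\rangle=F(-2sh).
\]
The function $F$ is entire. Since $\frac{d}{dt}\|\varphi_\mu\|^2=2\Im\mu\,\|P\varphi_\mu\|^2$, we have $\|\varphi_\mu\|\le1$ and $|F(\mu)|\le1$ for $\Im\mu\le0$.

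Take $\mu=-i\eta$ with $\eta>0$, and write $\varphi=\varphi_\mu$. Then
\[
\tfrac{d}{dt}P\varphi=(-iG(t)-\eta)P\varphi-ig(t)P\sigma^1_y\varphi,\qquad P\varphi(0)=0,
\]
and variation of constants gives $\|P\varphi(t)\|\le g/\eta$. Using $P\psi(t)=0$ and $(1-P)\sigma^1_y=\sigma^1_yP$, we also find
\[
\tfrac{d}{dt}\langle\psi(t),\varphi(t)\rangle=-ig(t)\langle\psi(t),\sigma^1_yP\varphi(t)\rangle.
\]
Hence $|1-F(-i\eta)|\le g^2t/\eta$.

In the lower half-plane, $\Re(1-F)$ is bounded and harmonic, and $\log|F|$ is subharmonic and nonpositive. For $\eta>g^2t$, the Poisson formula and inequality give
\begin{align*}
\int_\R\frac{\eta^2}{\mu^2+\eta^2}\Re(1-F(\mu))\,d\mu&=\pi\eta\Re(1-F(-i\eta))\le\pi g^2t,\\
-\int_\R\frac{\eta^2}{\mu^2+\eta^2}\log|F(\mu)|\,d\mu&\le-\pi\eta\log(1-g^2t/\eta).
\end{align*}
Let $\eta\to\infty$, using monotone convergence. The integrands of \eqref{eq:sum1} and \eqref{eq:sum2} are $2\Re(1-F)$ and $2\log|F|$, and $|d\mu|=2|dh|$. This proves both bounds. For a general $\psi$, decompose it into eigenvectors of $\sigma^3_y$ and use $\|v+v'\|^2\le2\|v\|^2+2\|v'\|^2$.
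\end{proof}

The next three proofs use the same cut. Given $n\ge2$, let $y$ be the first site of $[1,n-1]$ at which $|\Gamma_y|$ is minimal, and put $g=\gamma|\Gamma_y|$. This choice is independent of the fields $h_x$. For $\kappa\le1$ we have $\Prob(|\Gamma_y|>\kappa)\le e^{-c(n-1)\kappa^\alpha}$, and the $\Gamma_x$ are bounded. Therefore
\begin{equation}\label{eq:min}
\E g^2\le Cn^{-2/\alpha}.
\end{equation}

In a finite volume containing $[0,n]$, let $U(t)$ be the propagator, and let $U^0(t)$ be the propagator after the $\sigma^1_y$ term is deleted. The remaining Hamiltonian is a sum $H_-+H_+$. Here $H_-$ is supported on $x\le y$, $H_+$ is supported on $x\ge y$, and both commute with $\sigma^3_y$. They therefore commute with each other, also at different times, and
\begin{equation}\label{eq:cut}
[U^0(t)^*BU^0(t),A]=0=[U^0(t)^*AU^0(t),B]\qquad\text{for }A\in\A_{(-\infty,0]},\ B\in\A_{[n,\infty)}.
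\end{equation}
We apply Proposition \ref{prop:sumrule} with $h=h_y$ and all other random variables fixed.

\begin{proof}[Proof of Theorem \ref{thm:transmission}]
Let $w_\Lambda(t)=\|U(t)-U^0(t)\|_2$. Averaging \eqref{eq:sum1} over the $\sigma^3$ product basis gives $\E w_\Lambda(t)^2\le\pi\rho\,t\,\E g^2$ for $t\ge0$.

The function $w_\Lambda$ is even and subadditive, so $w_\Lambda(t)\le w_\Lambda(t+s)+w_\Lambda(s)$. Averaging over $s\in[0,T]$ gives
\[
\sup_{|t|\le T}w_\Lambda(t)\le\frac2T\int_0^{2T}w_\Lambda(s)\,ds,\qquad\text{hence}\qquad\E\sup_{|t|\le T}w_\Lambda(t)^2\le16\pi\rho\,T\,\E g^2.
\]
By \eqref{eq:cut}, $\|[\tau_t^\Lambda(A),B]\|_2\le4w_\Lambda(t)$ for $A,B$ in the unit balls. Let $\Lambda\uparrow\Z$, first for local $A$ and $B$, and then use density. Fatou's lemma and \eqref{eq:min} yield
\[
\E\sup_{|t|\le T}\sup_{A,B}\|[\tau_t(A),B]\|_2^2\le CTn^{-2/\alpha}.
\]
Markov's inequality now gives \eqref{eq:transmission}.

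For the last claim, choose $z'>z$ with $z'+2s<2/\alpha$. By \eqref{eq:transmission} and the Borel-Cantelli lemma, almost surely $t_{2^k}(2^{-(k+1)s})\ge2^{(k+1)z'}$ for all large $k$. Since $t_n(\epsilon)$ is non-decreasing in both $n$ and $\epsilon$, it follows that $t_n(n^{-s})\ge n^{z'}$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:protocol}]
(i) By \eqref{eq:cut}, the signal vanishes if $U$ is replaced by $U^0$. Hence
\[
\mathcal S(t)\le2\|(U(t)-U^0(t))\psi\|+2\|(U(t)-U^0(t))A\psi\|.
\]
By Proposition \ref{prop:sumrule} and \eqref{eq:min}, the expectation is at most $4(2\pi\rho\,t\,\E g^2)^{1/2}\le Ct^{1/2}n^{-1/\alpha}$.

(ii) We copy a bit from site to site by adiabatic passage. Let $h_*$ be a deterministic bound on $|h_x|$. Fix smooth functions $\xi$ and $\zeta$ on $[0,1]$ such that:
\begin{itemize}
\item $\xi=h_*+1$ on $[0,\frac13]$ and $\xi=-h_*-1$ on $[\frac23,1]$;
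\item $0\le\zeta\le1$, with $\zeta=1$ on $[\frac13,\frac23]$ and $\zeta=0$ near $0$ and $1$.
\end{itemize}
Choose $0<\beta<\min\{1,\alpha/2\}$ and $\delta>0$ with $1/\beta+2\delta<z$. Put $\bar g_x=\min\{1,\gamma|\Gamma_x|\}$. Let $\psi$ have all spins up, and let $A=\sigma^1_0$.

The protocol runs through the steps $x=1,\dots,n$, and step $x$ lasts a time $n^\delta\bar g_x^{-2}$. With $s\in[0,1]$ the rescaled time in that step, set
\[
g_x=\bar g_x\zeta(s),\qquad u_x+J_{x-1}=h_*+1,\qquad u_x-J_{x-1}=\xi(s).
\]
All other controls vanish, and after step $n$ all controls vanish.

During step $x$, every $\sigma^3_{x'}$ with $x'\ne x$ is conserved. Spin $x$ sees the transverse field $\bar g_x\zeta(s)$. Its longitudinal field is $h_x+h_*+1$ if spin $x-1$ is up, and $h_x+\xi(s)$ if spin $x-1$ is down. In both cases the total field has length at least $\bar g_x$. It ends pointing up in the first case and down in the second. By Lemma \ref{lem:adiabatic}, spin $x$, which starts up, ends aligned with spin $x-1$, up to a phase and an error of norm at most $C_kn^{-\delta k}/\bar g_x$. Here $k$ is arbitrary.

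Since $\beta<1$ and $2\beta<\alpha$, we have $\E(\sum_x\bar g_x^{-2})^\beta\le n\,\E\bar g_0^{-2\beta}\le Cn$. So $\sum_x\bar g_x^{-2}\le n^{1/\beta+\delta}$ with probability tending to one. On that event the steps end before time $n^z$, and the errors sum to at most $C_kn^{z-\delta k}$. Take $k>z/\delta$ and $B=\sigma^3_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entanglement}]
We bound $\lambda_1$ from below by an overlap, as in \cite{huang}. Let $n=\lceil2(1+t)^{\alpha/(\alpha+2)}\rceil$. If $n>L$, then $R_\nu(t)\le n\log2$ and we are done. Otherwise make the cut at $y\in[1,n-1]$.

The vector $U^0(t)\psi$ is a product of vectors on $[-L,y-1]$, $\{y\}$, and $[y+1,L]$. Its Schmidt rank across the bond $(0,1)$ is therefore at most $2^n$. It follows that $|\langle U^0(t)\psi,U(t)\psi\rangle|^2\le2^n\lambda_1$. The integrand of \eqref{eq:sum2} has a fixed sign, so \eqref{eq:sum2} and \eqref{eq:min} give
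\[
\E(-\log\lambda_1)\le n\log2+Ctn^{-2/\alpha}\le C(1+t)^{\alpha/(\alpha+2)}.
\]
Finally, $R_\nu\le\frac{\nu}{\nu-1}(-\log\lambda_1)$.
\end{proof}

\subsection{Proofs of results about transport}

For transport we must control a link over times much longer than $\kappa^{-2}$, during which it is crossed many times. We do this by comparing the dynamics with a slightly twisted copy of itself.

For a random operator $B$, write $\nn{B}=(\E\|B\|_2^2)^{1/2}$. Given a Hamiltonian $H_0$, put
\[
B(s)=e^{isH_0}Be^{-isH_0},\qquad B_I=\int_IB(s)\,ds,\qquad B_\tau=B_{[0,\tau]},\qquad\phi(\tau)=\min\{\tau,\sqrt\tau\}.
\]
The norm $\nn{B_I}$ depends on the interval $I$ only through its length. A bound $\nn{V_\tau}\le a\phi(\tau)$ says that the transition rate caused by $V$ is at most $a^2$ to lowest order.

\begin{proposition}\label{prop:golden}
Let $H_0,V,V'$ be random self-adjoint matrices, with $\|V\|$ and $\|V'\|$ bounded by a constant. Let $0<a\le1$ and $b\ge0$. Suppose that for $0\le\tau\le a^{-2}$,
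\begin{equation}\label{eq:hyp}
\nn{V_\tau}\le a\phi(\tau),\qquad\nn{V'_\tau}\le a\phi(\tau),\qquad\nn{(V-V')_\tau}\le b\phi(\tau).
\end{equation}
Then, with $N_a=2+2\log_2(1/a)$, for all $t\in\R$,
\[
\nn{e^{-it(H_0+V)}-e^{-it(H_0+V')}}^2\le3N_a^2\,ab\,|t|.
\]
\end{proposition}

\begin{proof}
Taking adjoints, we may assume $t>0$. Let $W(s)=e^{isH_0}e^{-is(H_0+V)}$ and $w(s)=\nn{W(s)-1}$. Define $W'$ and $w'$ in the same way from $V'$. We have $\frac{d}{ds}W=-iV(s)W$ and
\[
W(s+\tau)-W(s)=e^{isH_0}(W(\tau)-1)e^{-is(H_0+V)}.
\]
The unitary $Y(s)=W(s)W'(s)^*$ therefore satisfies
\begin{equation}\label{eq:increment}
\nn{Y(s+\tau)-Y(s)}\le w(\tau)+w'(\tau).
\end{equation}
Let $D=V-V'$. The quantity to be estimated is $d(t)^2$, where $d(t)=\nn{W(t)-W'(t)}$. Differentiating $\tr(W'^*W)$ and using cyclicity of the trace, we get
\[
d(t)^2=2-2\Re\E\tr\big(W'(t)^*W(t)\big)=-2\Im\int_0^t\E\tr\big(D(s)Y(s)\big)\,ds.
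\]

Put $\tau_k=2^{-k}t$ and
\[
\Sigma_k=\sum_{j=0}^{2^k-1}\E\tr\big(D_{[j\tau_k,(j+1)\tau_k]}\,Y(j\tau_k)\big).
\]
Since $Y$ is Lipschitz in norm, $\Sigma_k$ converges to the integral above. The difference $\Sigma_k-\Sigma_{k-1}$ is a sum of $t/(2\tau_k)$ terms, one for each odd $j$, of the form
\[
\E\tr\Big(D_{[j\tau_k,(j+1)\tau_k]}\big(Y(j\tau_k)-Y((j-1)\tau_k)\big)\Big).
\]
By the Cauchy-Schwarz inequality and \eqref{eq:increment}, for every $m\ge0$,
\begin{equation}\label{eq:dyadic}
d(t)^2\le2|\Im\Sigma_m|+t\sum_{k>m}\frac{\nn{D_{\tau_k}}\big(w(\tau_k)+w'(\tau_k)\big)}{\tau_k}.
\end{equation}
We note two facts. First, $\Sigma_0$ is real, because $Y(0)=1$. Second, if $\tau_m\le a^{-2}$, then
\begin{equation}\label{eq:log}
\sum_{k>m}\frac{\phi(\tau_k)^2}{\tau_k}=\sum_{k>m}\min\{\tau_k,1\}\le N_a.
\end{equation}

We first use \eqref{eq:dyadic} to bound $w$ itself. Let $\theta=\sup_{0<\tau\le a^{-2}}w(\tau)/\phi(\tau)$. Letting $\tau\to0$ in \eqref{eq:hyp} gives $\nn{V}\le a$. Hence $w(\tau)\le a\tau$, and $\theta$ is finite. For $1\le t\le a^{-2}$, apply \eqref{eq:dyadic} to the pair $(V,0)$ with $m=0$. By \eqref{eq:log},
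\[
w(t)^2\le a\theta N_a\,t=a\theta N_a\,\phi(t)^2.
\]
Thus $\theta^2\le\max\{a^2,a\theta N_a\}$, which gives $\theta\le aN_a$. The same bound holds for $w'$.

Now let $t>0$ be arbitrary, and let $m$ be minimal with $\tau_m\le a^{-2}$. The second term of \eqref{eq:dyadic} is at most $2N_a^2abt$. If $m=0$, the first term vanishes. If $m>0$, then $\tau_m>a^{-2}/2$, and $\nn{Y}=1$ gives $|\Sigma_m|\le(t/\tau_m)\,b\sqrt{\tau_m}\le\sqrt2\,abt$. Since $2\sqrt2\le N_a^2$, the claim follows.
\end{proof}

The next lemma verifies \eqref{eq:hyp} for the $XXZ$ chain. Up to time $s$, only $O(s)$ fields matter. Shifting all of them by $\pi/s$ reverses the sign of a hopping term but barely changes their joint distribution.

\begin{lemma}\label{lem:wegner}
Let $y_-<y_+$ be sites of a finite interval $\Lambda$. Put $\Lambda_-=\{x\in\Lambda:x\le y_-\}$, $\Lambda_+=\{x\in\Lambda:x\ge y_+\}$, and $N_\pm=\sum_{x\in\Lambda_\pm}S^3_x$. Let
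\[
H_0=G+\sum_{x\in\Lambda_-\cup\Lambda_+}h_xS^3_x,
\]
where the $h_x$ are i.i.d.\ with Fisher information $\mathcal I<\infty$. Assume that $G$ is deterministic and commutes with $N_+$ and $N_-$. Assume also that it consists of arbitrary on-site terms and nearest-neighbor terms of norm at most $C_0$. Let $B\in\A^1_{[y_-,y_+]}$ be deterministic, with $[N_\pm,B]=\pm B$. Then, with $C$ depending only on $C_0$ and $\mathcal I$,
\[
\big|\E\tr(B^*B(s))\big|\le\frac{C}{1+|s|},\qquad\nn{B_\tau}^2\le C\phi(\tau)^2\log(2+\tau).
\]
\end{lemma}

\begin{proof}
Since $\nn{B_\tau}^2=\int_0^\tau\!\int_0^\tau\E\tr(B^*B(s-s'))\,ds\,ds'$, the second bound follows from the first. It suffices to prove the first for $s\ge1$, because changing the sign of $s$ conjugates the correlation.

Let $F(h)=\tr(B^*B(s))$, so that $|F|\le1$. Put $\eta=\pi/s$ and $m=\lceil(v+1)s\rceil$, where $v$ is the velocity in \eqref{eq:LR}. Let $e_\pm$ be the indicator function of the sites of $\Lambda_\pm$ at distance less than $m$ from $y_\pm$.

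Adding $\eta N_\pm$ to $H_0$ multiplies $B(s)$ by $e^{\pm i\eta s}=-1$. If we shift only the fields in the support of $e_\pm$, then by Duhamel's formula and \eqref{eq:LR} the result changes in norm by at most
\[
\eta\sum_{x\in\Lambda_\pm:\ |x-y_\pm|\ge m}\int_0^s\|[S^3_x,B(s')]\|\,ds'\le C\eta s\,e^{vs-m}\le Ce^{-s},
\]
where the evolution in the integral is the one with the shifted fields. Hence $F(h+\eta e_\pm)=-F(h)+O(e^{-s})$, uniformly in $h$, and
\begin{equation}\label{eq:mixed}
4F(h)=F(h)-F(h+\eta e_-)-F(h+\eta e_+)+F(h+\eta e_-+\eta e_+)+O(e^{-s}).
\end{equation}

The derivative of the product density $p^{\otimes k}$ in the direction $(1,\dots,1)$ is $p^{\otimes k}\sum_j(p'/p)(h_j)$. The summands are independent and centered, with variance $\mathcal I$, so this derivative has $L^1$ norm at most $\sqrt{k\mathcal I}$. Thus shifting $k\le m$ fields by $\eta$ changes their joint density by at most $\eta\sqrt{m\mathcal I}$ in $L^1$.

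The supports of $e_-$ and $e_+$ are disjoint. The expectation of the first four terms on the right of \eqref{eq:mixed} is therefore the integral of $F$ against a product of two such differences of densities, and against the law of the remaining fields. Its modulus is at most $\eta^2m\mathcal I\le C/s$.
\end{proof}

For either model, in a finite interval $\Lambda$, define
\[
K_y=\sum_{x\in\Lambda,\ x<y}q_x,\qquad\chi_y(\lambda,t)=\big\|[e^{i\lambda K_y},e^{-itH_\Lambda}]\big\|_2\le2.
\]
Smallness of $\chi_y$ means that the amount of the conserved quantity carried past $y$ in time $t$ is typically much less than $1/|\lambda|$.

\begin{lemma}\label{lem:link}
There is a function $\epsilon(\kappa)$, tending to zero as $\kappa\to0$, with the following property. For all small $\kappa$, all $\lambda,t\in\R$, and all $\Lambda\supset[y-3,y+3]$,
\[
\E\big(\chi_y(\lambda,t)^2\,\big|\,y\text{ is $\kappa$-weak}\big)\le C|\lambda t|\,\kappa^2\log^4(1/\kappa)+\epsilon(\kappa).
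\]
\end{lemma}

\begin{proof}
Suppose that $[H_0,K_y]=0$, and put $V'=e^{i\lambda K_y}Ve^{-i\lambda K_y}$. Then
\[
\big\|[e^{i\lambda K_y},e^{-it(H_0+V)}]\big\|_2=\big\|e^{-it(H_0+V')}-e^{-it(H_0+V)}\big\|_2.
\]
Moreover $V'_\tau=e^{i\lambda K_y}V_\tau e^{-i\lambda K_y}$ has the same norm as $V_\tau$. In each of the three cases below we verify \eqref{eq:hyp} with
\[
a=C_1\kappa\log(1/\kappa),\qquad b=C_2|\lambda|a,
\]
for sufficiently large constants $C_1,C_2$. Proposition \ref{prop:golden} then gives the first term of the asserted bound.

\emph{The Ising chain.} Condition on everything except $h_y$. Let $V=\gamma\Gamma_y\sigma^1_y$ and $H_0=H_\Lambda-V$. As in the discussion before \eqref{eq:cut}, $[H_0,K_y]=0$.

Let $B$ be independent of $h_y$ and anticommute with $\sigma^3_y$. Write $B=B^++B^-$ with $[\sigma^3_y,B^\pm]=\pm2B^\pm$. Then $B^\pm(s)$ equals $e^{\pm2ih_ys}$ times an operator independent of $h_y$, and the two components are orthogonal. Plancherel's theorem in $h_y$ gives
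\[
\nn{B_\tau}^2\le\min\{\tau^2,\pi\rho\tau\}\,\|B\|^2.
\]
This applies to $B=V$ and to $B=V-V'$. We have $\|V\|\le\gamma\kappa$ and $\|V-V'\|\le|\lambda|\,\|[K_y,V]\|\le C|\lambda|\kappa$, so \eqref{eq:hyp} follows.

\emph{Weak bonds.} Condition on all $J_x$ and $\Delta_x$. Let $B=\sigma^-_{y-1}\sigma^+_y$, $V=J_y(B+B^*)$, and $H_0=H_\Lambda-V$. Lemma \ref{lem:wegner} applies with $y_-=y-1$ and $y_+=y$, and $K_y=N_-$. Since $V'=J_y(e^{-i\lambda}B+e^{i\lambda}B^*)$, we obtain \eqref{eq:hyp} for $\tau\le a^{-2}$.

\emph{Strong fields.} Condition on all $J_x$ and $\Delta_x$, and on $h_y=h$, where $|h|\ge1/\kappa$. We first produce a weak bond by a Schrieffer-Wolff transformation \cite{sw}. Write
\[
H_\Lambda=hS^3_y+T+H',\qquad T=T_++T_-,\qquad T_+=T_-^*=\sigma^+_y(J_y\sigma^-_{y-1}+J_{y+1}\sigma^-_{y+1}).
\]
Then $H'$ commutes with $S^3_y$ and with the magnetization on each side of $y$. Let $T'_+=[T_+,H']$ and $T'_-=(T'_+)^*$. Define the anti-self-adjoint operator
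\[
\Theta=\Theta_1+\Theta_2,\qquad\Theta_1=h^{-1}(T_+-T_-),\qquad\Theta_2=h^{-2}(T'_+-T'_-).
\]
Since $[S^3_y,T_\pm]=\pm T_\pm$ and $[S^3_y,T'_\pm]=\pm T'_\pm$, we have $[\Theta_1,hS^3_y]=-T$ and $[\Theta_2,hS^3_y]=-[\Theta_1,H']$. Hence
\[
[\Theta,H_\Lambda]=-T+[\Theta_1,T]+[\Theta_2,T+H'].
\]

Let $\mathcal G$ be the event that $|h_x|\le\log(1/\kappa)$ for $0<|x-y|\le2$. Its probability tends to one as $\kappa\to0$. On $\mathcal G$,
\[
\|\Theta\|\le C\kappa,\qquad\|\Theta_2\|\le C\kappa^2\log(1/\kappa),\qquad\|[\Theta_2,T+H']\|\le C\kappa^2\log^2(1/\kappa).
\]
Taylor's formula
\[
e^\Theta H_\Lambda e^{-\Theta}=H_\Lambda+[\Theta,H_\Lambda]+\int_0^1(1-u)\,e^{u\Theta}[\Theta,[\Theta,H_\Lambda]]e^{-u\Theta}\,du
\]
and the identity $[\Theta_1,T]=2h^{-1}[T_+,T_-]$ now show that, on $\mathcal G$,
\[
e^\Theta H_\Lambda e^{-\Theta}=hS^3_y+H'+h^{-1}[T_+,T_-]+E,\qquad\|E\|\le C\kappa^2\log^2(1/\kappa).
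\]
Here $E$ is self-adjoint and belongs to $\A_{[y-3,y+3]}$. We set $E=0$ outside $\mathcal G$. With $B=\sigma^-_{y-1}\sigma^3_y\sigma^+_{y+1}$, a direct computation gives
\[
[T_+,T_-]=J_y^2(S^3_y-S^3_{y-1})+J_{y+1}^2(S^3_y-S^3_{y+1})+J_yJ_{y+1}(B+B^*).
\]

Let $V=h^{-1}J_yJ_{y+1}(B+B^*)+E$. Let $H_0$ be $hS^3_y+H'$ plus the on-site terms of $h^{-1}[T_+,T_-]$. Lemma \ref{lem:wegner} applies with $y_\pm=y\pm1$, and $K_y=N_-$. The first part of $V$ is then treated as in the case of weak bonds. For the second part, note that $\tau\le\phi(\tau)/a$ when $\tau\le a^{-2}$. Hence
\[
\nn{E_\tau}\le\tau\,C\kappa^2\log^2(1/\kappa)\le CC_1^{-2}a\,\phi(\tau).
\]
The contribution of $E$ to $V-V'$ has norm at most $|\lambda|\,\|[K_y,E]\|\le C|\lambda|\,\|E\|$, and is bounded in the same way. This proves \eqref{eq:hyp}.

Finally, on $\mathcal G$ we have $\|e^{-itH_\Lambda}-e^{-it(H_0+V)}\|\le2\|\Theta\|\le C\kappa$ for all $t$. The lemma follows with $\epsilon(\kappa)=C\kappa^2+4\Prob(\mathcal G^c)$.
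\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transport}]
We first show that, for each fixed $\theta>0$,
\begin{equation}\label{eq:onecut}
\E\,\chi_x(\theta\ell^{-1/2},t)^2\to0\qquad(\ell\to\infty),
\end{equation}
uniformly in $|t|\le\ell^z$, in $x$, and in $\Lambda\supset[x-3,x+\ell+3]$.

Since $z<\frac12+\frac2\alpha$, we can choose $\beta>0$ and $\delta$ with $z-\frac12<2\beta$ and $\alpha\beta<\delta<1$. Put
\[
\lambda=\theta\ell^{-1/2},\qquad\kappa=\ell^{-\beta},\qquad r=\lfloor\ell^\delta\rfloor.
\]
For $x<y\le x+r$, Duhamel's formula and the orthogonality of the $q_x$ give
\[
\|e^{i\lambda K_y}-e^{i\lambda K_x}\|_2\le\lambda\|K_y-K_x\|_2\le C\lambda\sqrt r.
\]
Hence $\chi_x^2\le2\chi_y^2+C\lambda^2r$ for each such $y$.

Let $\mathcal W$ be the set of $\kappa$-weak sites in $(x,x+r]$. Its cardinality is binomial with mean $\bar n\ge cr\kappa^\alpha$, and $\Prob(|\mathcal W|<\bar n/2)\le4/\bar n$ by Chebyshev's inequality. On the complementary event, averaging over $y\in\mathcal W$ gives
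\[
\chi_x^2\le C\lambda^2r+\frac4{\bar n}\sum_{y\in\mathcal W}\chi_y^2.
\]
Taking expectations and applying Lemma \ref{lem:link} to each $y$, we obtain
\[
\E\chi_x^2\le\frac{16}{cr\kappa^\alpha}+C\lambda^2r+C\lambda|t|\kappa^2\log^4(1/\kappa)+4\epsilon(\kappa).
\]
Each term tends to zero by the choice of $\beta$ and $\delta$. This proves \eqref{eq:onecut}.

Next let $M=K_{x'}-K_x$, where $0<x'-x\le C_3\ell$. Then $M$ is a sum of at most three linear combinations, with bounded coefficients, of commuting Pauli operators that are independent signs under $\tr$. The fourth-moment bound for such sums and the triangle inequality for the Schatten $4$-norm give $\|M^2\|_2\le CC_3\ell$. Since $\|[K_x,K_{x'}]\|\le C$, we also have
\[
\|e^{i\lambda M}-e^{i\lambda K_{x'}}e^{-i\lambda K_x}\|\le C\lambda^2.
\]
Using $|e^{iu}-1-iu|\le u^2/2$, we conclude that
\[
\lambda\big\|[M,e^{-itH_\Lambda}]\big\|_2\le\chi_x+\chi_{x'}+C\lambda^2+\lambda^2\|M^2\|_2.
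\]
With $\lambda=\theta\ell^{-1/2}$ this becomes
\[
\ell^{-1/2}\|\tau_t^\Lambda(M)-M\|_2\le\theta^{-1}(\chi_x+\chi_{x'})+C(1+C_3)\theta.
\]
Take the mean square and let $\Lambda\uparrow\Z$. Then let $\ell\to\infty$, using \eqref{eq:onecut}, and finally let $\theta\to0$. This proves the theorem when $f$ is the indicator function of a bounded interval, and hence for step functions.

A function $f\in C_c(\R)$ is a uniform limit of step functions $f_j$ supported in a common bounded interval. By orthogonality, $\|Q_\ell(f)-Q_\ell(f_j)\|_2\le C_f\|f-f_j\|_\infty$ for $\ell\ge1$, and $\tau_t$ preserves $\|\cdot\|_2$. The theorem therefore holds for $f$. If $\alpha<4/3$, we may take $z>2$, which gives \eqref{eq:diffusion} with $D=0$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The Quantum Ising Chain}

Let $J_x,\Gamma_x,h_x$ in \eqref{eq:ising} be uniformly distributed on $[-1,1]$. More generally, let them have bounded densities of compact support, with the density of $\Gamma_x$ bounded below near zero. Then $\alpha=1$, and for every $\gamma>0$:
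\begin{itemize}
\item $t_n(\epsilon)\ge n^{2-o(1)}$ almost surely, so the butterfly velocity is zero;
\item the mean R\'enyi entropies of index larger than one, starting from a $\sigma^3$ product state, are $O(t^{1/3})$;
\item energy fluctuations on scale $\ell$ are frozen up to time $\ell^z$ for every $z<5/2$.
\end{itemize}
The first-order rate $\kappa$ would give the exponents $1$, $1/2$, and $3/2$, which are compatible with ballistic signals and with normal diffusion.

For small $\gamma$ the chain is expected to be localized, and then these bounds are far from sharp. For large $\gamma$ it is commonly expected to thermalize. Our results show that, whether or not it does, it is not a normal diffusive conductor at infinite temperature for any $\gamma$. In a thermalizing regime, \eqref{eq:prediction} suggests that the first two exponents are exact. We have not proved matching bounds for the static chain.

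\subsection{The Heisenberg Chain}

The isotropic chain corresponds to $\Delta_x=2J_x$ in \eqref{eq:xxz}. Theorem \ref{thm:transport} applies with $\alpha=1$ in the following two cases.

In the first, the $J_x$ are uniformly distributed on $[0,1]$ and the $h_x$ are Gaussian, with any positive variance. In the second, the couplings are constant and the fields have the Cauchy density
\[
p(h)=\frac{W}{\pi(h^2+W^2)},
\]
with any $W>0$. Here $\mathcal I=1/(2W^2)$ and $\Prob(|h_0|\ge1/\kappa)\ge c\kappa$.

In both cases, and for any anisotropy, magnetization fluctuations on scale $\ell$ are frozen up to time $\ell^z$ for every $z<5/2$. In particular, an arbitrarily weak Cauchy field makes spin transport in the Heisenberg chain subdiffusive. The same conclusion holds for fields of finite Fisher information with any tail exponent $\alpha<4/3$. By comparison, the light cone of \cite{baldwin} excludes diffusive spreading for $\alpha<1/2$.

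\appendix

\section{Lieb-Robinson and Adiabatic Bounds}

We use the following case of \cite[Theorem 3.1]{nsy}. Let $H$ be a Hamiltonian on a finite interval, consisting of arbitrary on-site terms and nearest-neighbor terms of norm at most $C_0$. There are constants $C$ and $v$, depending only on $C_0$, such that for disjoint sets $X,Y$ and $A\in\A_X^1$, $B\in\A_Y^1$,
\begin{equation}\label{eq:LR}
\|[e^{itH}Ae^{-itH},B]\|\le C\min\{|X|,|Y|\}\,e^{v|t|-d(X,Y)}.
\end{equation}
By Duhamel's formula, \eqref{eq:LR} implies that $\tau_t^\Lambda(A)$ converges in norm as $\Lambda\uparrow\Z$ for every local $A$, even when the fields are unbounded.

The adiabatic estimate used for Theorem \ref{thm:protocol} is of a standard type. We include a proof by Berry's iteration \cite{berry}, to make the dependence on the gap explicit.

\begin{lemma}\label{lem:adiabatic}
Let $H(s)=b_1(s)\sigma^1+b_3(s)\sigma^3$ for $0\le s\le1$, where $b=(b_1,b_3)$ is real, smooth, and constant near both endpoints. Suppose that $|b(s)|\ge g$ with $0<g\le1$, and that $\epsilon=(Tg^2)^{-1}\le1$. Let $i\dot\psi=TH(s)\psi$, where $\psi(0)$ is a unit eigenvector of $H(0)$ for its positive eigenvalue. Then, for every $k$, $\psi(1)$ is within $C_k\epsilon^k/g$ of a unit eigenvector of $H(1)$ for its positive eigenvalue. The constant $C_k$ depends only on $k$ and on bounds for $b$ and its derivatives.
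\end{lemma}

\begin{proof}
Write $f=O_*(c)$ if $|\partial_s^mf|\le C_m\,c\,g^{-m}$ for all $m\ge0$. We have
\[
H=\omega_0(\cos\theta_0\,\sigma^3+\sin\theta_0\,\sigma^1),\qquad\omega_0^{-1}=O_*(1/g),\qquad\dot\theta_0=O_*(1/g).
\]
Replacing $\psi$ by $e^{i\theta_0\sigma^2/2}\psi$ turns the generator into $T\omega_0\sigma^3-\frac12\dot\theta_0\sigma^2$. After a constant rotation about the third axis, this has the original form, with
\[
\theta_1=\arctan\delta_1,\qquad\omega_1=\omega_0(1+\delta_1^2)^{1/2},\qquad\delta_1=\frac{\dot\theta_0}{2T\omega_0}=O_*(\epsilon).
\]
Iterating, we obtain $\omega_j^{-1}=O_*(1/g)$ and $\dot\theta_j=O_*(\epsilon^j/g)$. For $j\ge1$, the angle $\theta_j$ vanishes near both endpoints. After $k+1$ such rotations, the generator differs from $T\omega_k\sigma^3$ by a term of norm $|\dot\theta_k|/2\le C_k\epsilon^k/g$. Duhamel's formula completes the proof.
\end{proof}

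\begin{thebibliography}{99}

\bibitem{agarwal} K.~Agarwal, S.~Gopalakrishnan, M.~Knap, M.~M\"uller, and E.~Demler, \emph{Anomalous diffusion and Griffiths effects near the many-body localization transition}, Phys. Rev. Lett. \textbf{114} (2015), 160401.

\bibitem{baldwin} C.~L. Baldwin, \emph{Sub-ballistic operator growth in spin chains with heavy-tailed random fields}, arXiv:2409.17242.

\bibitem{begg} C.~L. Baldwin, A.~Ehrenberg, A.~Y. Guo, and A.~V. Gorshkov, \emph{Disordered Lieb-Robinson bounds in one dimension}, PRX Quantum \textbf{4} (2023), 020349, arXiv:2208.05509.

\bibitem{baa} D.~M. Basko, I.~L. Aleiner, and B.~L. Altshuler, \emph{Metal-insulator transition in a weakly interacting many-electron system with localized single-particle states}, Ann. Phys. \textbf{321} (2006), 1126--1205.

\bibitem{berry} M.~V. Berry, \emph{Quantum phase corrections from adiabatic iteration}, Proc. R. Soc. Lond. A \textbf{414} (1987), 31--46.

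\bibitem{chulaevsky} V.~Chulaevsky, \emph{On the regularity of the conditional distribution of the sample mean}, Markov Process. Related Fields \textbf{21} (2015).

\bibitem{denisov} S.~A. Denisov, \emph{An evolution equation as the WKB correction in long-time asymptotics of Schr\"odinger dynamics}, Comm. Partial Differential Equations \textbf{33} (2008), 307--319.

\bibitem{dghp} W.~De~Roeck, L.~Giacomin, F.~Huveneers, and O.~Pro\'sniak, \emph{Absence of normal heat conduction in strongly disordered interacting quantum chains}, arXiv:2408.04338.

\bibitem{dho} W.~De~Roeck, F.~Huveneers, and S.~Olla, \emph{Subdiffusion in one-dimensional Hamiltonian chains with sparse interactions}, J. Stat. Phys. \textbf{180} (2020), 678--698.

\bibitem{ek} A.~Elgart and A.~Klein, \emph{Many-body localization for the random XXZ spin chain in fixed energy intervals}, arXiv:2602.01441.

\bibitem{gpsz} T.~Gorin, T.~Prosen, T.~H. Seligman, and M.~\v{Z}nidari\v{c}, \emph{Dynamics of Loschmidt echoes and fidelity decay}, Phys. Rep. \textbf{435} (2006), 33--156.

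\bibitem{hss} E.~Hamza, R.~Sims, and G.~Stolz, \emph{Dynamical localization in disordered quantum spin systems}, Commun. Math. Phys. \textbf{315} (2012), 215--239.

\bibitem{huang} Y.~Huang, \emph{Dynamics of R\'enyi entanglement entropy in diffusive qudit systems}, IOP SciNotes \textbf{1} (2020), 035205.

\bibitem{huveneers} F.~Huveneers, \emph{Many-body localization: an introduction for mathematicians}, arXiv:2609.39462.

\bibitem{imbrie} J.~Z. Imbrie, \emph{On many-body localization for quantum spin chains}, J. Stat. Phys. \textbf{163} (2016), 998--1048.

\bibitem{nr} B.~Nachtergaele and J.~Reschke, \emph{Slow propagation in some disordered quantum spin chains}, arXiv:1906.10167.

\bibitem{nsy} B.~Nachtergaele, R.~Sims, and A.~Young, \emph{Quasi-locality bounds for quantum lattice systems. I. Lieb-Robinson bounds, quasi-local maps, and spectral flow automorphisms}, J. Math. Phys. \textbf{60} (2019), 061101.

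\bibitem{nrh} A.~Nahum, J.~Ruhman, and D.~A. Huse, \emph{Dynamics of entanglement and transport in 1D systems with quenched randomness}, Phys. Rev. B \textbf{98} (2018), 035118, arXiv:1705.10364.

\bibitem{ss} A.~Scardicchio and S.~L. Sondhi, \emph{On rare nonresonant regions and subdiffusive transport in an interacting disordered quantum chain}, arXiv:2609.13834.

\bibitem{sw} J.~R. Schrieffer and P.~A. Wolff, \emph{Relation between the Anderson and Kondo Hamiltonians}, Phys. Rev. \textbf{149} (1966), 491--492.

\bibitem{tt} T.~Tao and C.~Thiele, \emph{Nonlinear Fourier analysis}, arXiv:1201.5129.

\bibitem{young} L.~C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. \textbf{67} (1936), 251--282.

\end{thebibliography}

\end{document}
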